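# Sharp perturbation theorems for the exponential type of a measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borichev and Sodin proved that exponentially small perturbations do not increase the exponential type of a measure. We determine, for every measure ν, the exact amount by which adding ν can increase the type. In particular, we characterize the measures whose addition never changes it. We also find necessary and sufficient conditions on the error terms in the Borichev–Sodin theorem, and prove a converse to that theorem at the critical bandwidth. The main tool is a new formula for the type in terms of local orthogonal polynomials.

## 1. Introduction

Measures on ℝ are non-negative and of at most polynomial growth, and $m$ is Lebesgue measure. Let $\mathcal E(a)$ be the Fourier image of $C_0^\infty(-a,a)$. It consists of the entire functions of exponential type less than $a$ that decay on ℝ faster than any power. The *type* of μ is
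$$T(\mu)=\inf\{a>0:\ \mathcal E(a)\text{ is dense in }L^2(\mu)\}.$$
The space $\mathcal E(a)$ is *stably dense* in $L^2(\mu)$ if it is dense in $L^2((1+|x|)^s\mu)$ for all $s\ge0$.

### Known results

For functions $\omega,\psi\ge0$, put $V_x=[x-e^{-\psi(x)},x+e^{-\psi(x)}]$ and let $2V_x$ be the concentric double. Consider the condition that, for some $C$,
$$\mu(V_x)\le Ce^{\omega(x)}\big(\tilde\mu(2V_x)+e^{-2\psi(x)}\big),\qquad x\in\mathbb R.\tag{1}$$

Borichev and Sodin [BS, Theorem 1.3] treat $\omega=n\log(1+|x|)$ and $\psi=\delta|x|$ with $\delta>0$. They prove that if (1) holds and $\mathcal E(a)$ is stably dense in $L^2(\tilde\mu)$, then $\mathcal E(a)$ is dense in $L^2(\mu)$. Hence $T(\mu)\le T(\tilde\mu)$. Their examples show that errors of size $e^{-o(|x|)}$ can change the type.

Poltoratski [P1] expressed $T(\mu)$ through auxiliary weights and "$d$-uniform sequences", and rederived the Borichev–Sodin inequality. In [P2, §5] he removed the weights when $T(\mu)<\infty$, leaving the infinite case open. In [P2, §7] he observed that the type is not subadditive: two measures of type zero can have a sum of infinite type. Baranov and Woracek [BW] extended [BS] to other growth scales of de Branges chains; for exponential type they recover the result of [BS]. See [P3] for a recent account of the subject.

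To my knowledge, neither a characterization of the type-preserving perturbations nor a sharp bound for the effect of a general perturbation was known.

### New results

Intervals are bounded and, unless written otherwise, of the form $[u,v)$. Let $x_I$ be the centre of $I$, and put $w(I)=|I|^2/(1+x_I^2)$. Following Beurling and Malliavin, a *long sequence* is a sequence of disjoint intervals with $\sum w(I_n)=\infty$. Put
$$\chi_k(\mu,I)=|I|^{-k}\min\{\|P\|_{L^2(\mu|_I)}:\ P\text{ monic of degree }k\}.$$

**Definition.** Let $d>0$ and $0<\theta\le1$.

* $I$ is *$d$-thin* for μ if $\chi_k(\mu,I)\le6^{-k}$ for $k=\lfloor d|I|\rfloor$.
* $I$ is *$(d,\theta)$-solid* for ν if no interval $J\subset I$ with $|J|\ge\theta|I|$ is $d$-thin for ν.
* ν is *$d$-porous* if, for some θ, there is no long sequence of $(d,\theta)$-solid intervals.
* The *outer type* of ν is $T^*(\nu)=\pi\inf\{d:\nu\text{ is $d$-porous}\}$, with $\inf\emptyset=\infty$.

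**Theorem 1 (exact perturbation bound).**

(a) *For all measures $\tilde\mu$ and ν,*
$$T(\tilde\mu+\nu)\le T(\tilde\mu)+T^*(\nu).$$

(b) *The bound is sharp for every ν. For each $t<T^*(\nu)$ there is a measure $\tilde\mu\le m$ with $T(\tilde\mu)=0$ and $T(\tilde\mu+\nu)\ge t$. Thus $T(\tilde\mu+\nu)=T(\tilde\mu)$ for all $\tilde\mu$ if and only if $T^*(\nu)=0$.*

(c) *More generally, let $\omega\ge0$ be Lipschitz with $\int\omega(x)(1+x^2)^{-1}dx<\infty$. Let γ be a non-negative measure on a strip $\{(x,y):|x-y|\le D\}$, with marginals $\gamma_1,\gamma_2$. Suppose that $\mu=\gamma_1+\nu$ and $\gamma_2\le e^\omega\tilde\mu$. Then*
$$T(\mu)\le T(\tilde\mu)+T^*(\tau),\qquad\text{where }\ \tau(X)=\nu(X)+\int_{X\times\mathbb R}|x-y|^2\,d\gamma .$$

In (c), we reweight $\tilde\mu$, move its mass from $y$ to $x$, and add ν. Only the "cost measure" τ enters the bound.

A type-preserving perturbation need not decay at all. Let $\mathcal C$ be the set of non-negative integers with ternary digits 0 and 2. Every sufficiently long interval has a subinterval of fixed relative length that misses $\mathcal C+[0,1]$. So every ν carried by $\mathcal C+[0,1]$ has $T^*(\nu)=0$.

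If ν is carried by a discrete set Λ, then $\chi_k(\nu,I)=0$ for $k\ge\#(\Lambda\cap I)$. Hence $T^*(\nu)\le\pi D^*(\Lambda)$, where $D^*$ is the exterior Beurling–Malliavin density.

**Theorem 2 (exact form of the Borichev–Sodin inequality).** *Let $\omega,\psi\ge0$ be Lipschitz. Condition (1) implies $T(\mu)\le T(\tilde\mu)$ for all $\mu,\tilde\mu$ if and only if both of the following hold:*

(i) $\int\omega(x)(1+x^2)^{-1}dx<\infty$;

(ii) *for some $\eta>0$ there is no long sequence of intervals with $\sup_I\psi\le\eta|I|$.*

Condition (ii) holds for $\psi=\delta|x|$. It also holds for $\psi=\operatorname{dist}(\cdot,\mathcal C)$, which vanishes on an unbounded set. The harmlessness of the factor $e^\omega$ by itself is a standard consequence of the multiplier theorem; the new part is (ii).

The theorem of [BS] also covers the critical value $a=T(\tilde\mu)$. At that value no larger class of additive perturbations is admissible.

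**Theorem 3 (converse at the endpoint).** *Fix $a>0$ and ν. The following are equivalent:*

(i) *whenever $\mathcal E(a)$ is stably dense in $L^2(\tilde\mu)$, it is dense in $L^2(\tilde\mu+\nu)$;*

(ii) *$\int e^{\delta|x|}d\nu<\infty$ for some $\delta>0$.*

Theorems 1 and 2 rest on the following formula. Its proof does not use [P1] or [P2].

**Theorem 4 (type formula).** *Let $d>0$.*

(a) *If there is a long sequence of $d$-thin intervals for μ, then $T(\mu)\le\pi d$.*

(b) *If there is none, then $T(\mu)\ge\pi d$.*

*Thus $T(\mu)=\pi\inf\{d:\text{there is a long sequence of $d$-thin intervals for }\mu\}$.*

In §8 we use it to settle the case left open in [P2, §5].

Part (a) ends with the logarithmic-integral argument familiar from Beurling's gap theorem. Part (b) follows the Beurling–Malliavin pattern, also used in [P1], of a short partition followed by a multiplier. Its new ingredient is a product of Cauchy transforms of local orthogonal polynomials.

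## 2. Preliminaries

The one deep result we use is the multiplier theorem [BM].

> If $\Omega\ge0$ is Lipschitz and $\int\Omega(x)(1+x^2)^{-1}dx<\infty$, then for each $\varepsilon>0$ there is an entire function $\Psi\not\equiv0$ of exponential type at most ε with $|\Psi|\le e^{-\Omega}$ on ℝ.

We also use the standard inequality
$$\log|G(z)|\le a|\operatorname{Im}z|+\mathcal P[\log|G|](z)\tag{2}$$
for $G$ of exponential type at most $a$ and bounded on ℝ. Here $\mathcal P$ is the Poisson integral.

**Long sequences.** We need three facts.

(L1) Disjoint intervals with $|I|\le2(1+|x_I|)^{1/2}$ have $\sum w(I)<\infty$, since $w(I)\le C\int_I(1+|x|)^{-3/2}dx$. So, after deleting some members, any long sequence is *reduced*: $|I_n|\to\infty$, $|x_{I_n}|\le|I_n|^2$ and $0\notin\overline{I_n}$.

(L2) If $0\notin \bar I$, then $|x|\le2|x_I|$ on $I$ and $w(I)\le4$. Hence a long sequence stays long when each member is replaced by a subinterval of relative length at least a fixed $\theta>0$.

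(L3) Let $\omega\ge0$ be Lipschitz with $\int\omega(1+x^2)^{-1}dx<\infty$, and let $\eta>0$. Then there is no long sequence with $\sup_I\omega\ge\eta|I|$. Indeed, $\omega\ge\eta|I|/2$ on a fixed proportion of such an $I$, so $\int_I\omega(1+x^2)^{-1}dx\ge cw(I)$ when $0\notin\bar I$.

We call $I$ *large* if $|x_I|\le|I|^3$ and $|I|$ exceeds a threshold depending on the measures and parameters at hand. Subintervals of fixed relative length in a reduced sequence are eventually large.

**Polynomials.** Moving a zero of $P$ to the nearest point of $\bar I$ does not increase $|P|$ on $I$. So $\chi_k(\mu,I)$ is the minimum of $\|p\|_{L^2(\mu|_I)}$ over the *normalized polynomials*
$$p(x)=\prod_{j=1}^k\frac{x-\lambda_j}{|I|},\qquad\lambda_j\in\bar I.$$
They satisfy $|p|\le1$ and $|p'|\le k/|I|$ on $\bar I$. In particular, $\chi_k$ is non-increasing in $k$.

Call $I$ *$(d,A)$-thin* if $\chi_k(\mu,I)\le e^{-A|I|}$ for some $k\le d|I|$. Since $e^2>6$, a $(d,2d)$-thin interval is $d$-thin.

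For real λ, the mean of $\log|x-\lambda|$ over a set $X$ is at least $\log(|X|/(2e))$. By Jensen's inequality, for $X\subset I$,
$$\chi_k(m|_X,I)\ge|X|^{1/2}\Big(\frac{|X|}{2e|I|}\Big)^k.\tag{3}$$
The constant 6 in the definition of thinness is chosen to exceed $2e$.

## 3. Thin intervals and the upper bound

**Lemma 1.** *Let $a>\pi d$. There is $\kappa>0$ with the following property. For every large $d$-thin interval $I$ there are a point $x_0$ with $[x_0-\kappa|I|,x_0+\kappa|I|]\subset I$ and an entire function $G$ of exponential type at most $a$, with only real zeros, such that*
$$\sup_{\mathbb R}|G|\le1,\qquad|G(x_0)|\ge\tfrac1{30},\qquad\|G\|_{L^2(\mu)}\le e^{-\kappa|I|}.$$

*Proof.* Fix $b$ with $\pi d<b<\min(a,3\pi d/e)$. Put $\ell=|I|$, $k=\lfloor d\ell\rfloor$ and $s=\pi/b$. Take a monic $P$ of degree $k$ with real zeros and $\|P\|_{L^2(\mu|_I)}\le(\ell/6)^k$. Let $t_1<\dots<t_k$ be the progression of step $s$ centred at $x_I$. Put $Q(z)=\prod(z-t_j)$ and $S(z)=\sin b(z-t_1)$.

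On the boundary of the rectangle
$$\mathcal D=\{|\operatorname{Re}z-x_I|\le ks/2,\ |\operatorname{Im}z|\le1/b\}$$
we have $1\le|S|\le2$. Let $M=\max_{\partial\mathcal D}|P/Q|$. By the maximum principle, $|P/Q|\le M$ outside $\mathcal D$. Also $M\ge1$, because $P/Q\to1$ at infinity.

The entire function $G_0=SP/(2MQ)$ therefore satisfies $|G_0|\le1$ on $\mathcal D\cup\mathbb R$, and $|G_0(z_0)|\ge1/2$ at some $z_0\in\partial\mathcal D$. The interval $|x-\operatorname{Re}z_0|\le1/b$ has harmonic measure at least $1/2$ at $z_0$. By (2), it contains a point $x_0$ with $|G_0(x_0)|\ge(2e)^{-2}>1/30$. Since $ks\le(\pi d/b)\ell$, we have $\operatorname{dist}(x_0,\mathbb R\setminus I)\ge\rho\ell$ for a fixed $\rho>0$.

On ℝ we have $|S(x)|\le b|x-t_j|$, so partial fractions give
$$\Big|\frac SQ\Big|\le b\sum_j\frac1{|Q'(t_j)|}=\frac{b\,(2/s)^{k-1}}{(k-1)!}\le\frac{\pi k}2\Big(\frac{2e}{ks}\Big)^k.$$
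Hence $\|G_0\|_{L^2(\mu|_I)}\le k\,(e\ell/(3ks))^k$. This is at most $e^{-c\ell}$, because $e\ell/(3ks)\to eb/(3\pi d)<1$.

Finally, put $N=\lfloor(a-b)\rho\ell/e\rfloor$ and $L(z)=(\sin u/u)^N$, where $u=(a-b)(z-x_0)/N$. For real $x\notin I$,
$$|L(x)|\le e^{-N}(\rho\ell/|x-x_0|)^N.$$
Polynomial growth of μ and $|x_I|\le\ell^3$ give $\int_{\mathbb R\setminus I}|L|^2d\mu\le\ell^Ce^{-2N}$. Take $G=G_0L$. ∎

**Lemma 2.** *For $G$ as in Lemma 1, let $n(t)$ count the zeros in $[x_0-t,x_0+t]$ with multiplicity. For $r\ge1/a$,*
$$\int_0^r\frac{n(t)}t\,dt\le\frac{2ar}\pi+4,\qquad n(2r)\le8ar,\tag{4}$$
$$|G(z)|\ge e^{-16ar}\prod_{G(\lambda)=0,\ |\lambda-x_0|<2r}\frac{|z-\lambda|}{3r}\qquad(|z-x_0|\le r).\tag{5}$$

*Proof.* We have $|G(z)|\le e^{a|\operatorname{Im}z|}$, so Jensen's formula gives the first bound in (4). Using it with radius $2er$ gives the second.

Let $B$ be the Blaschke product of the zeros of $G$ in the disc $|z-x_0|<2r$. The function $2ar-\log|G/B|$ is non-negative and harmonic there, and it is at most $6ar$ at $x_0$. By Harnack's inequality it is at most $18ar$ for $|z-x_0|\le r$. For such $z$, each Blaschke factor has modulus at least $|z-\lambda|/(3r)$. ∎

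**Proof of Theorem 4(a).** Take a reduced long sequence of $d$-thin intervals. Let $a>\pi d$ and $\varepsilon>0$. Suppose $g\in L^2(\mu)$ satisfies $\int fg\,d\mu=0$ for all $f\in\mathcal E(a+\varepsilon)$. Fix $\phi\in\mathcal E(\varepsilon)$ and put
$$F(z)=\int\frac{\phi(x)g(x)}{x-z}\,d\mu(x).$$

For a large member $I$ of the sequence, take $G$ from Lemma 1. The function $x\mapsto\phi(x)(G(x)-G(z))/(x-z)$ belongs to $\mathcal E(a+\varepsilon)$. Therefore $G(z)F(z)=\int G\phi g\,(x-z)^{-1}d\mu$, and
$$|G(t\pm i)F(t\pm i)|\le Ce^{-\kappa|I|},\qquad t\in\mathbb R.$$

Put $r=\min(\kappa,\kappa/(80a))\,|I|$. By (4) and (5), and since $\log(6e)<3$, the mean of $\log|G(t\pm i)|$ over $|t-x_0|\le r/2$ is at least $-40ar$. So the mean of $\log|F(t\pm i)|$ there is at most $\log C-\kappa|I|/2$. Thus
$$\int_I\frac{\log^-|F(t\pm i)|}{1+t^2}\,dt\ge c\,w(I).$$

Summing over the sequence shows that both logarithmic integrals diverge. Since $F$ is bounded for $|\operatorname{Im}z|\ge1$, it vanishes off ℝ. Hence $\phi g\mu=0$ for every φ, and $g=0$. So $T(\mu)\le a+\varepsilon$. ∎

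The next lemma says that thinness improves on a subinterval of comparable length.

**Lemma 3.** *Let $0<d<d'$, $A>0$ and $0<\theta\le1$. There is $\sigma>0$ such that every large $d$-thin interval $I$ contains an interval $K$, with $|K|\ge\sigma|I|$, all of whose subintervals $J$ with $|J|\ge\theta|K|$ are $(d',A)$-thin.*

*Proof.* Choose $d<a/\pi<d_1<d_2<d'$, and take $G$ and $x_0$ from Lemma 1. Put $r=\alpha|I|$, where $\alpha\le\kappa$ will be chosen last. The constants $c,C$ below do not depend on α or $I$. The *density* of an interval is the number of zeros of $G$ in it divided by its length.

Fix $c_0>0$ with $(1-c_0)d_1>a/\pi$. By (4), for large $r$ there is $t\in[c_0r,r]$ with $n(t)\le2d_1t$. So $[x_0-t,x_0+t)$ has density at most $d_1$.

Fix an integer $M\ge6$ with $12d_2/(M\theta)\le d'-d_2$, and cut this interval into $M$ equal parts. If some part has density above $d_2$, then another part has density lower than that of the whole by at least $(d_2-d_1)/M$. Pass to that part and repeat. The process stops after at most $Md_1/(d_2-d_1)$ steps. It yields an interval $K_1$ with $|K_1|\ge cr$, all of whose $M$ parts have density at most $d_2$.

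Let $K$ be the middle third of $K_1$, and put $\Delta=|K_1|/M$. Let $J\subset K$ with $|J|\ge\theta|K|$. The zeros $\lambda_1,\dots,\lambda_k$ of $G$ at distance less than Δ from $J$ number
$$k\le d_2(|J|+4\Delta)\le d'|J|.$$
Both Δ and $|J|$ are at least $cr$. So (4) and (5) give
$$|G(x)|\ge e^{-Cr}\prod_{j=1}^k\frac{|x-\lambda_j|}{|J|},\qquad x\in J.$$
Thus $\chi_k(\mu,J)\le e^{Cr-\kappa|I|}$. Since $|J|\le r$, it suffices to take $\alpha\le\kappa/(C+A)$. ∎

## 4. The lower bound: proof of Theorem 4(b)

Assume there is no long sequence of $d$-thin intervals. Fix $0<a<b<\pi d$ and $\beta\in(0,1)$ with $\pi\beta d>b$. Let $I'$ denote the interval concentric with $I$ of length $\beta|I|$. We construct a non-zero $g\in L^2(\mu)$ that annihilates $\mathcal E(a)$.

### Step 1. A partition

Consider the dyadic subintervals of the *blocks* $[2^j,2^{j+1})$ and $[-2^{j+1},-2^j)$, $j\ge0$. Call such an interval $I$ *bad* if $I'$ is $d$-thin or $|I|\le|x_I|^{1/2}$.

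The maximal bad intervals form a finite tiling of each block. By the assumption and (L1), they satisfy $\sum w(I)<\infty$. In particular, for $j_0$ large, no block with $j\ge j_0$ is bad. In these blocks, take the dyadic parents of the maximal bad intervals, and keep the maximal ones among these parents.

We obtain a partition $\{I_n\}$ of $\mathbb R\setminus[-2^{j_0},2^{j_0})$ into intervals that are not bad. Their lengths $\ell_n$ and centres $x_n$ satisfy
$$\sum_n\frac{\ell_n^2}{x_n^2}<\infty,\qquad\ell_n>|x_n|^{1/2},\qquad I_n'\text{ is not $d$-thin}.\tag{6}$$
By increasing $j_0$, we make all $\ell_n$ as large, and all $\ell_n/|x_n|$ as small, as needed in terms of $b,d,\beta$.

### Step 2. A majorant

Put
$$\Omega_n(z)=\frac{\ell_n^3\,|z|^2}{x_n^2\,(\ell_n^2+|z-x_n|^2)},\qquad\Omega=\sum_n\Omega_n.$$
The series converges locally uniformly, $\Omega(z)=O(|z|^2)$ near 0, and
$$\int_{\mathbb R}\frac{\Omega(x)}{x^2}\,dx=\pi\sum_n\frac{\ell_n^2}{x_n^2}<\infty.$$

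Let $z=x+iy$ and $\ell_n\le r$. Since $|z|^2\le2x_n^2+2|z-x_n|^2$,
$$\Omega_n(z)\le2r\frac{\ell_n^2}{x_n^2}+4\int_{I_n}\frac{r^2\,dt}{r^2+(x-t)^2}.$$
Summing gives
$$\sum_{\ell_n\le r}\Omega_n(z)\le Cr.\tag{7}$$

Fix $\eta>0$. For large $|z|$, the indices with $\ell_n>\eta|z|$ have $|x_n|\ge2|z|$. For them, $\Omega_n(z)\le2|z|(\ell_n/|x_n|)^3$, and these terms sum to $o(|z|)$. Together with (7) for $r=\eta|z|$, this proves
$$\Omega(z)=o(|z|),\qquad z\to\infty.\tag{8}$$
In particular, $\Omega(z)\le C|z|$ everywhere.

Next, for real $x$ and $t$,
$$\Omega(x)\le12\,\Omega(t)+C|x-t|.$$
Indeed, put $r=|x-t|$. If $r\ge|x|/2$, use $\Omega(x)\le C|x|$. Otherwise $\Omega_n(x)\le12\,\Omega_n(t)$ whenever $\ell_n>r$, and (7) handles the other terms.

Consequently $\tilde\Omega(t)=\sup_{x\in\mathbb R}(\Omega(x)-C|x-t|)$ is Lipschitz, and $\Omega\le\tilde\Omega\le12\,\Omega$ on ℝ. The multiplier theorem applies to every positive multiple of $\tilde\Omega$.

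### Step 3. Local factors

Fix $n$, and write $\ell=\ell_n$ and $k=\lfloor d\beta\ell\rfloor$. Let $P_n$ be the monic polynomial of degree $k$ of least norm in $L^2(\mu|_{I_n'})$. Its zeros lie in $\overline{I_n'}$, it is orthogonal to polynomials of lower degree, and by (6),
$$h_n:=\int_{I_n'}P_n^2\,d\mu>(\beta\ell/6)^{2k}.\tag{9}$$
Let $\rho_n$ be the probability measure $h_n^{-1}P_n^2\,\mu|_{I_n'}$. Orthogonality to $t\mapsto(P_n(z)-P_n(t))/(z-t)$ gives the classical identity
$$q_n(z):=\frac1{h_n}\int_{I_n'}\frac{P_n(t)\,d\mu(t)}{z-t}=\frac1{P_n(z)}\int\frac{d\rho_n(t)}{z-t}.\tag{10}$$

Let $Z_n$ be the set of zeros of $\sin bz$ in $I_n$, and put $N=k+1-\#Z_n$. Since $\beta d>b/\pi$, we have $N\ge c\ell$. Put
$$Q_n(z)=(z-\xi)^N\prod_{\zeta\in Z_n}(z-\zeta),$$
where the real number ξ is chosen so that $(Q_nq_n)'(0)=0$. By (10), this condition reads
$$\frac N\xi=\sum_{P_n(\lambda)=0}\frac1\lambda+\frac{\int t^{-2}d\rho_n}{\int t^{-1}d\rho_n}-\sum_{\zeta\in Z_n}\frac1\zeta.$$
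Each $1/\lambda$, each $1/\zeta$, and the middle term equal $1/x_n+O(\ell/x_n^2)$. Hence $1/\xi=1/x_n+O(\ell/x_n^2)$. So ξ exists and $|\xi-x_n|\le C_0\ell$, where $C_0\ge1$ depends only on $b,d,\beta$. We may assume $\ell/|x_n|\le1/(8C_0)$.

Put $c_n=Q_n(0)q_n(0)$ and $R_n=Q_nq_n/c_n$. We estimate $R_n$ in two regions.

*The region $|z-x_n|\ge4C_0\ell$.* By (10), $Q_nq_n$ is the product of $\int\frac{z-x_n}{z-t}\,d\rho_n(t)$ and $2k+1$ factors $\big(\frac{z-t}{z-x_n}\big)^{\pm1}$ with $|t-x_n|\le C_0\ell$. Each of these is within $1/3$ of 1. So $\Phi=\log(Q_nq_n)$ is an analytic function of $u=\ell/(z-x_n)$ in the disc $|u|\le1/(4C_0)$, and $|\Phi|\le C\ell$. In particular, $|c_n|\ge e^{-C\ell}$.

The point $z=0$ corresponds to $u_0=-\ell/x_n$, where $\Phi'(u_0)=0$. Apply the maximum principle to $(\Phi(u)-\Phi(u_0))/(u-u_0)^2$. This gives
$$|\log R_n(z)|\le C\ell|u-u_0|^2=\frac{C\ell^3|z|^2}{x_n^2|z-x_n|^2}\le C'\Omega_n(z).\tag{11}$$

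*The region $|z-x_n|\le4C_0\ell$.* Here $\Omega_n(z)\ge c\ell$ and $|Q_n(z)|\le(5C_0\ell)^{k+1}$. By (10), $|q_n(z)|\le\operatorname{dist}(z,I_n')^{-k-1}$.

Combining the two regions, we get a constant $C_1$ independent of $n$ such that
$$|R_n(z)|\le e^{C_1\Omega_n(z)}\quad\text{whenever}\quad\operatorname{dist}(z,I_n')\ge(1-\beta)\ell_n/4.\tag{12}$$

### Step 4. The annihilator

Let Π be the monic polynomial whose zeros are those of $\sin bz$ in $[-2^{j_0},2^{j_0})$. Put
$$R(z)=\frac{\Pi(z)}{\sin bz}\prod_nR_n(z).$$
The product converges by (11), and all zeros of the sine are cancelled. So $R$ is analytic off $\bigcup_n\overline{I_n'}$, and $R(0)\ne0$.

Near $\overline{I_n'}$ we have $R=U_nq_n$, where
$$U_n=\frac{\Pi\,Q_n}{c_n\sin bz}\prod_{i\ne n}R_i$$
is analytic. Take a rectangle with horizontal sides $\operatorname{Im}z=\pm1/b$ whose vertical sides cross the two components of $I_n\setminus\overline{I_n'}$ at points where $|\sin bx|=1$. On its boundary $|\sin bz|\ge1$, so $|Q_n/\sin bz|\le(5C_0\ell_n)^{k+1}$ inside. Also $|\Pi|\le e^{C\ell_n}$ on $I_n$, by (6). Now (9) and (12) give
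$$|U_n|\le h_n^{1/2}e^{C\ell_n+C_1\Omega}\quad\text{on }I_n'.\tag{13}$$

Put $\varepsilon=(b-a)/2$. For a large constant $C_2$, take an entire $\Psi\not\equiv0$ of type at most ε with $|\Psi|\le e^{-C_2\tilde\Omega}$ on ℝ. Define
$$g=\Psi U_nP_n/h_n\ \text{ on }I_n',\qquad g=0\ \text{ elsewhere}.$$
Since $\Omega\ge c\ell_n$ on $I_n$, (13) gives $\|g\|_{L^2(\mu|_{I_n'})}\le e^{-\ell_n}$ when $C_2$ is large. So $g\in L^2(\mu)$.

For $C_2$ large we also have
$$\log|\Psi(z)|+C_1\Omega(z)\le2\varepsilon|y|\qquad(z=x+iy,\ |z|\text{ large}).\tag{14}$$
This is clear if $C_1\Omega(z)\le\varepsilon|y|$. Otherwise (8) gives $|y|\le|x|$, so $\Omega(z)\le2\Omega(x)$ term by term. Then $|y|\le2C_1\Omega(x)/\varepsilon$. Since $\tilde\Omega(t)\ge\Omega(x)/2$ for $|t-x|\le c\,\Omega(x)$, we get $\mathcal P[\tilde\Omega](z)\ge c'\Omega(z)$, with $c'$ independent of $C_2$. Now (2) gives (14) once $c'C_2\ge C_1$.

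Let $\Gamma_j$ be the boundary of a rectangle with horizontal sides $y=\pm2^j$, whose vertical sides pass through points within $\pi/b$ of $\pm2^j$ where $|\sin bx|=1$. The points $\pm2^j$ are endpoints of the partition. So, for large $j$, (12) applies on $\Gamma_j$ for every $n$. Also $|\sin bz|\ge e^{b|y|}/3$ on $\Gamma_j$.

Every $f\in\mathcal E(a)$ satisfies $|f(z)|\le C_s(1+|z|)^{-s}e^{a|y|}$ for all $s$. By (14), $f\Psi R=O(|z|^{-1})$ on $\Gamma_j$, uniformly in $j$. Apply Cauchy's formula inside $\Gamma_j$, use the definition of $q_n$ on a small contour around each $I_n'$, and let $j\to\infty$. We obtain
$$(f\Psi R)(z)=\int\frac{f(t)g(t)}{z-t}\,d\mu(t),\qquad z\notin\mathbb R.$$

The left side is not identically zero when $f\not\equiv0$, so $g\ne0$ in $L^2(\mu)$. Replacing $f(t)$ by $(i-t)f(t)$ and taking $z=i$ gives $\int fg\,d\mu=0$. Thus $T(\mu)\ge a$ for every $a<\pi d$. ∎

## 5. Proof of Theorem 1

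**Parts (a) and (c).** Part (a) is the case of (c) in which γ is carried by the diagonal. In (c), note that $\tau\le\max(1,D^2)\mu$, so τ has polynomial growth. We may assume that $T(\tilde\mu)$ and $T^*(\tau)$ are finite.

Take $d_1>T(\tilde\mu)/\pi$, and take $d_2$ such that τ is $d_2$-porous, with constant θ. Choose $d_1'>d_1$, $d_2'>d_2$ and $d>d_1'+d_2'$. It suffices to prove $T(\mu)\le\pi d$. Put $A=2d+1$, and let σ be given by Lemma 3 for τ with parameters $(d_2,d_2',A,1)$.

By Theorem 4(b), $\tilde\mu$ has a reduced long sequence of $d_1$-thin intervals. Lemma 3 and (L2) give a long sequence $K_n$, all of whose subintervals of relative length at least θσ are $(d_1',A)$-thin for $\tilde\mu$.

Discard the $K_n$ that are $(d_2,\theta)$-solid for τ. By porosity, the sequence stays long. Each remaining $K_n$ contains an interval of relative length at least θ that is $d_2$-thin for τ. Apply Lemma 3 to that interval.

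We obtain a long sequence of intervals $J$ that are both $(d_1',A)$-thin for $\tilde\mu$ and $(d_2',A)$-thin for τ. By (L3), we may also assume $\omega\le|J|$ on $J$.

Let $p_1,p_2$ be normalized polynomials for $J$ witnessing the two thinness properties. Let $J^-$ be $J$ shortened by $D+1$ at each end. If $x\in J^-$ and $|x-y|\le D$, then $y\in J$. Since $|p_i|\le1$ and $|p_1'|\le d$ on $J$,
$$|p_1(x)p_2(x)|^2\le2|p_1(y)|^2+2d^2|x-y|^2|p_2(x)|^2.$$
Integrate against γ and add the contribution of ν:
$$\int_{J^-}|p_1p_2|^2d\mu\le2e^{|J|}\int_J|p_1|^2d\tilde\mu+(1+2d^2)\int_J|p_2|^2d\tau\le Ce^{(1-2A)|J|}.$$

For large $J$, the degree $k$ of $p_1p_2$ is at most $d|J^-|$, and $(|J|/|J^-|)^k$ is bounded. So $\chi_k(\mu,J^-)\le e^{-2d|J^-|}$. The intervals $J^-$ thus form a long sequence of $d$-thin intervals for μ. Theorem 4(a) gives $T(\mu)\le\pi d$.

**Part (b).** Let $0<\pi d<T^*(\nu)$, so that ν is not $d$-porous. Using (L1) and (L2), choose inductively finite families $\mathcal F_j$, $j\ge1$, of $(d,4^{-j})$-solid intervals with
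$$1\le\sum_{I\in\mathcal F_j}w(I)\le5.$$
We arrange that all the chosen intervals are disjoint and that their closures avoid 0.

Let $I^\circ$ be concentric with $I$ and of length $|I|/100$. Let $U$ be the union of all the $I^\circ$, and put $\tilde\mu=m|_{\mathbb R\setminus U}$. The $I^\circ$ form a long sequence of $\tilde\mu$-null intervals, so $T(\tilde\mu)=0$ by Theorem 4(a).

Let $J$ be $d$-thin for $\tilde\mu+\nu$, with $|J|\ge2$. Since $\frac{48}{49}\cdot\frac1{2e}>\frac16$, inequality (3) forces $|J\cap U|>|J|/49$. On the other hand, if $J$ meets $I^\circ$ and $J\not\subset I$, then $|J\cap I|\ge49|I^\circ|$.

Hence $J$ lies in a single $I\in\mathcal F_j$ and meets $I^\circ$. As $J$ is also $d$-thin for ν, solidity gives $|J|<4^{-j}|I|$. In particular $|x_J|\ge|x_I|/2$. So disjoint intervals of this kind inside $I$ satisfy $\sum w(J)\le4^{1-j}w(I)$.

These bounds have a finite sum over all $I$ and $j$, and intervals with $|J|<2$ are covered by (L1). So $\tilde\mu+\nu$ has no long sequence of $d$-thin intervals. By Theorem 4(b), $T(\tilde\mu+\nu)\ge\pi d$. ∎

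## 6. Proof of Theorem 2

**Sufficiency.** Assume (i), (ii) and (1), and let $L$ be a Lipschitz constant for ψ. Cut each $[n,n+1)$ into $\lceil e^{\psi(n)+L}\rceil$ equal cells. Denote all these cells by $X_j$ and their centres by $y_j$. Then $X_j\subset V_{y_j}$, and the intervals $2V_{y_j}$ have bounded overlap.

By (1), we can write $\mu|_{X_j}=\mu_j+\nu_j$ with
$$\|\mu_j\|\le Ce^{\omega(y_j)}\tilde\mu(2V_{y_j}),\qquad\|\nu_j\|\le Ce^{\omega(y_j)-2\psi(y_j)}.$$
Put
$$\nu=\sum_j\nu_j,\qquad\gamma=\sum_{j:\ \mu_j\ne0}\frac{\mu_j\otimes\tilde\mu|_{2V_{y_j}}}{\tilde\mu(2V_{y_j})}.$$
Then $\mu=\gamma_1+\nu$ and $\gamma_2\le e^{\omega+C}\tilde\mu$. On the support of the $j$-th term of γ we have $|x-y|\le3e^{-\psi(y_j)}$. So Theorem 1(c) applies, and its cost measure satisfies
$$\tau([n,n+1))\le e^{\omega_1(n)-\psi(n)},\qquad\omega_1(x)=\omega(x)+C\log(2+|x|).$$

It remains to show that τ is $d$-porous for every $d>0$. Take η from (ii), and take $\theta\in(0,1]$ with $L\theta\le\eta/4$ and $8d\theta<\eta$.

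By (ii), (L1) and (L3), every long sequence has arbitrarily long members $I$ with $\sup_I\psi>\eta|I|$ and $\sup_I\omega_1<\eta|I|/4$. Such an $I$ contains an interval $J$ of length $\theta|I|$ on which $\psi\ge3\eta|I|/4$. If $|I|$ is large enough,
$$\chi_0(\tau,J)^2=\tau(J)\le C|I|e^{-\eta|I|/2}\le e^{-4d|J|}.$$
So $J$ is $d$-thin and $I$ is not $(d,\theta)$-solid. Thus $T^*(\tau)=0$.

**Necessity of (ii).** Suppose (ii) fails, and put $\nu=e^{-\psi}m$. Given $d$ and θ, put $\eta=d\theta\log(3/e)$ and take a reduced long sequence with $\sup_I\psi\le\eta|I|$. Let $I$ be a large member, let $J\subset I$ with $|J|\ge\theta|I|$, and let $k=\lfloor d|J|\rfloor$. By (3),
$$\chi_k(\nu,J)\ge e^{-\eta|I|/2}(2e)^{-k}>6^{-k}.$$
So $I$ is $(d,\theta)$-solid. Hence $T^*(\nu)=\infty$.

Theorem 1(b) gives $\tilde\mu$ with $T(\tilde\mu+\nu)>T(\tilde\mu)=0$. Yet $\mu=\tilde\mu+\nu$ satisfies (1), because $\nu(V_x)\le Ce^{-2\psi(x)}$.

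**Necessity of (i).** We use de Branges' theorem [dB, Theorem 63], as stated in [BS, Appendix A]: if $\omega\ge0$ is uniformly continuous, $\int\omega(1+x^2)^{-1}dx=\infty$ and $\int e^\omega d\tilde\mu<\infty$, then $T(\tilde\mu)=0$. If (i) fails, take $\mu=(1+x^2)^{-1}m$ and $\tilde\mu=e^{-\omega}\mu$. Then (1) holds, $T(\mu)=\infty$ and $T(\tilde\mu)=0$. ∎

## 7. Proof of Theorem 3

If (ii) holds, then $\mu=\tilde\mu+\nu$ satisfies (1) with $\omega=0$ and $\psi=\delta|x|/2$. So (i) follows from [BS, Theorem 1.3]. Now suppose that (ii) fails. We construct a measure $\tilde\mu$ violating (i).

**An entire function.** Cut ℝ into cells of length $1/(a+1)$. For each $\delta>0$ there are arbitrarily distant cells $J$ with $\nu(J)\ge e^{-\delta|x_J|}$. So we can choose cells $J_n$, with $t_n=\operatorname{dist}(0,J_n)$, and positive integers $k_n$ such that
$$t_1\ge10,\qquad t_{n+1}\ge10t_n,\qquad2^{k_n}\nu(J_n)\ge t_n^4,\qquad\sum k_n/t_n\le1.$$
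For real α, and with $E^*(z)=\overline{E(\bar z)}$, put
$$H(z)=\prod_n(1-iz/t_n)^{k_n},\qquad E(z)=e^{-i(az+\alpha)}H(z),\qquad B=(E+E^*)/2.$$

On ℝ we have $B=|H|\cos\varphi$, where $\varphi(x)=ax+\alpha+\sum k_n\arctan(x/t_n)$ and $a\le\varphi'\le a+1$. Also $|H|\ge1$ on ℝ, and $|H|^2\ge2^{k_n}$ on $J_n$. Choose α so that 0 is a limit point of $\varphi(x_{J_n})$ modulo π. Then $|\cos\varphi|\ge1/2$ on $\overline{J_n}$ for all $n$ in an infinite set $\mathcal N$.

For $z=x+iy$ with $y\ge0$, the function $\Theta=E^*/E$ satisfies $|\Theta|\le e^{-2ay}$ and $|\Theta'|\le2a+2$. Moreover $|E|\ge e^{ay}$ and $B=E(1+\Theta)/2$. We conclude:

* The zero set Λ of $B$ is real and separated, and it lies at positive distance from $\bigcup_{n\in\mathcal N}J_n$.
* $|B'(\lambda)|\ge a|H(\lambda)|$ for $\lambda\in\Lambda$.
* $|B(z)|\ge ce^{a|y|}$ for $|y|\ge1$, and also on vertical lines through real points where $\Theta=1$.

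**The measure.** Put
$$m_n(z)=\frac1{\nu(J_n)}\int_{J_n}\frac{t\,d\nu(t)}{t-z},\qquad M=\prod_{n\in\mathcal N}m_n,\qquad M_n=\prod_{j\in\mathcal N\setminus\{n\}}m_j.$$
We have $|m_n(z)-1|\le2|z|/t_n$ for $|z|\le t_n/3$, and $|m_n(z)|\le2t_n/|z|$ for $|z|\ge3t_n$. For a given $z$, at most one $n$ is in neither case, and for that $n$ we have $|m_n(z)|\le C|z|/\operatorname{dist}(z,J_n)$.

Hence $M$ decays faster than any power of $|z|$ outside any fixed uniform neighbourhood of the cells $J_n$, $n\in\mathcal N$. Also $\sup_{n\in\mathcal N}\sup_{J_n}|M_n|<\infty$. Finally, $M\ne0$ on Λ, since $t/(t-\lambda)$ has constant sign on each of these cells. Define
$$\tilde\mu=\sum_{\lambda\in\Lambda}|M(\lambda)|\,|H(\lambda)|^{-2}\,\delta_\lambda.$$

**Non-density in $L^2(\tilde\mu+\nu)$.** Let $f\in\mathcal E(a)$. Integrate $fM/B$ over expanding rectangles whose vertical sides pass through real points where $\Theta=1$, at distance at least 1 from the cells. This gives
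$$\sum_{\lambda\in\Lambda}\frac{M(\lambda)}{B'(\lambda)}f(\lambda)-\sum_{n\in\mathcal N}\frac1{\nu(J_n)}\int_{J_n}\frac{tM_n(t)}{B(t)}f(t)\,d\nu(t)=0.$$
The first sum is a bounded functional on $L^2(\tilde\mu)$, since $\sum|M(\lambda)|<\infty$. The second is bounded on $L^2(\nu)$, since $\sum t_n^22^{-k_n}/\nu(J_n)<\infty$. Their difference is non-zero on the indicator of a point of Λ. So $\mathcal E(a)$ is not dense in $L^2(\tilde\mu+\nu)$.

**Stable density in $L^2(\tilde\mu)$.** A bounded functional on $L^2((1+|x|)^s\tilde\mu)$ has the form $f\mapsto\sum c_\lambda f(\lambda)$, where $c_\lambda H(\lambda)$ decays faster than any power. Suppose it annihilates $\mathcal E(a)$.

Then it annihilates every entire $f$ of type at most $a$ that is polynomially bounded on ℝ. To see this, apply it to $f(rz)\phi((1-r)z)$, where $\phi\in\mathcal E(a)$ and $\phi(0)=1$, and let $r\uparrow1$.

Define $B_N$ like $B$, using the $N$-th partial product of $H$. Then $|B_N|\le|H|$ on ℝ. Fix $\lambda_0\in\Lambda$, apply the functional to $(B_N(z)-B_N(\lambda_0))/(z-\lambda_0)$, and let $N\to\infty$. Dominated convergence gives $c_{\lambda_0}B'(\lambda_0)=0$. So the functional is zero. ∎

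## 8. A question of Poltoratski

A discrete sequence $\Lambda=\{\lambda_j\}_{j\in\mathbb Z}$, in increasing order, is *$d$-uniform* if there is a partition of ℝ into intervals $I_n$ with $|I_n|\to\infty$ and $\sum w(I_n)<\infty$, such that $\Delta_n:=\#(\Lambda\cap I_n)=(d+o(1))|I_n|$ and
$$\sum_n\frac1{1+x_{I_n}^2}\Big(\Delta_n^2\log|I_n|-\sum_{\lambda,\lambda'\in\Lambda\cap I_n,\ \lambda\ne\lambda'}\log|\lambda-\lambda'|\Big)<\infty.\tag{15}$$
Let $\lambda_j^*$ be the closed interval centred at $\lambda_j$ whose length is one third of the distance from $\lambda_j$ to the rest of Λ.

In [P2, §5] it is proved that, when $T(\mu)<\infty$, the number $T(\mu)/\pi$ is the largest $d$ for which some $d$-uniform sequence satisfies
$$\sum_j\frac{\log\mu(\lambda_j^*)}{1+j^2}>-\infty\tag{16}$$
(and is 0 if there is no such $d$). It is left open there whether $T(\mu)=\infty$ implies that such sequences exist for arbitrarily large $d$. It does.

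**Corollary 5.** *If $0<\pi d<T(\mu)\le\infty$, then some $d$-uniform sequence satisfies (16).*

*Proof.* Take $d<d_1<T(\mu)/\pi$ and $\beta=d/d_1$. By Theorem 4(a), there is no long sequence of $d_1$-thin intervals. Step 1 of §4 gives a partition satisfying (6) with $d_1$ in place of $d$.

Fix a large member $I$, and put $\ell=|I|$ and $k=\lfloor d\ell\rfloor$. Cut $I'$ into equal cells of length between $\frac12e^{-3d\ell}$ and $e^{-3d\ell}$. Let $X$ be the set of centres of the cells of mass at least $e^{-9d\ell}$. The other cells have total mass at most $2\ell e^{-6d\ell}$, and $\mu(I')\le\ell^C$.

So every normalized polynomial $p$ of degree $k$ for $I'$ satisfies
$$6^{-k}<\|p\|_{L^2(\mu|_{I'})}\le\ell^{C}\big(\max_X|p|+e^{-3d\ell}\big).$$
Hence $\max_X|p|\ge e^{-2d\ell}$. In particular, $\#X\ge k+1$.

Choose Fekete points $y_0,\dots,y_k\in X$, that is, points maximizing $\prod_{i<j}|y_i-y_j|$. By maximality, for each $j$,
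$$\prod_{i\ne j}\frac{|y_j-y_i|}{|I'|}=\max_{x\in X}\prod_{i\ne j}\frac{|x-y_i|}{|I'|}\ge e^{-2d\ell}.\tag{17}$$

Let Λ be the union of these points over all large members of the partition. By (17), the bracket in (15) is $O(\ell_n^2)$, so Λ is $d$-uniform. Also by (17), the points in $I$ are $e^{-2d\ell}$-separated. So each corresponding interval $\lambda^*$ contains the cell centred at λ, and $\log\mu(\lambda^*)\ge-9d\ell$. Since $|j|\asymp|\lambda_j|$ for large $|j|$, (16) follows from $\sum\ell_n^2/x_n^2<\infty$. ∎

## References

[BM] A. Beurling, P. Malliavin, *On Fourier transforms of measures with compact support*, Acta Math. 107 (1962), 291–309.

[BS] A. Borichev, M. Sodin, *Weighted exponential approximation and non-classical orthogonal spectral measures*, Adv. Math. 226 (2011), 2503–2545; arXiv:1004.1795.

[BW] A. Baranov, H. Woracek, *Stability of order and type under perturbation of the spectral measure*, Rev. Mat. Iberoam. 35 (2019), 963–1026.

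[dB] L. de Branges, *Hilbert Spaces of Entire Functions*, Prentice-Hall, 1968.

[P1] A. Poltoratski, *A problem on completeness of exponentials*, Ann. of Math. 178 (2013), 983–1016; arXiv:1006.1840.

[P2] A. Poltoratski, *Type alternative for Frostman measures*, arXiv:1803.00520. (The type in [P1] and [P2] equals $2T(\mu)$.)

[P3] A. Poltoratski, *Complex Analysis in completeness, spectral and scattering problems*, arXiv:2608.28801.
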